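# The Refael–Moore entanglement law and Dyson's singularity for critical random chains of any width

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the mean ground-state entanglement entropy of $L$ consecutive spins is $\frac{\ln2}{3}\ln L+O(1)$ in the random XX chain and $\frac{\ln 2}{6}\ln L+O(1)$ in the critical random transverse-field Ising chain, as predicted by Refael and Moore. We prove the first law, together with Dyson's singularity of the density of states, for critical chiral wires of any width. The disorder may be arbitrarily weak and need not have a density. The proof uses the Bolthausen–Goldsheid idea of extracting a scalar Brownian potential from a product of random matrices.

## 1. Introduction

### Previous results

Using Fisher's non-rigorous strong-disorder renormalization [F], Refael and Moore [RM] predicted that critical random chains have logarithmic entanglement entropy, with the coefficient of the clean chain multiplied by $\ln2$. Numerics support this [La]. To my knowledge, no logarithmic upper or lower bound has been proved for these chains. The closest rigorous results are these.

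- Localization at the Fermi energy gives bounded entropy [AS, EPS].
- For a different critical system, the weakly disordered dimer model, Müller, Pastur and Schulte [MPS] proved a lower bound $c\ln L$.
- For the finite random hopping chain, Marković and Schulz-Baldes [MS] described the two localization centres of the eigenvector of smallest positive energy, and deduced a lower bound on transport.

Dyson's singularity [D] was proved for scalar chains by Kotowski and Virág [KV]. De Moor, Sadel and Schulz-Baldes [DSS] proved it for models that reduce to $2\times2$ transfer matrices. For multichannel wires it has been derived in the physics literature in special continuum models [BMF, GT]. Shapiro [S] proved localization for such wires away from the critical case studied here.

### Results

Let $\omega_n=(A_n,B_n)$, $n\in\mathbb Z$, be i.i.d. pairs in $GL_m(\mathbb C)$. On pairs $\Psi=(\psi,\varphi)$ of elements of $\ell^2(\mathbb Z;\mathbb C^m)$ define
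$$H(\psi,\varphi)=(D^*\varphi,D\psi),\qquad (D\psi)_n=A_n\psi_n-B_n\psi_{n-1}.$$
Put $T_n=A_n^{-1}B_n$. For $n\ge j$ put $T(n,j)=T_n\cdots T_{j+1}$ and $T(j,n)=T(n,j)^{-1}$. Let $\gamma_1\ge\dots\ge\gamma_m$ be the Lyapunov exponents, and write $s_1\ge s_2\ge\cdots$ for singular values. We assume throughout:

**(A1)** $\|A_0\|$ and $\|B_0\|$ are bounded, and $\mathbb E(\|A_0^{-1}\|^\epsilon+\|B_0^{-1}\|^\epsilon)<\infty$ for some $\epsilon>0$.

**(A2)** Exactly one exponent, $\gamma_k$, is zero.

We shall see that $\sigma^2=\lim_n n^{-1}\mathbb E(\ln s_k(T(n,0)))^2$ exists.

Let $\chi_L$ be the projection onto the sites $1,\dots,L$. Let $p_i$ be the eigenvalues of $\chi_L1_{(-\infty,0)}(H)\chi_L$ on the range of $\chi_L$. The entanglement entropy, Rényi entropies and particle-number variance of the free-fermion ground state are
$$S_L=-\sum_i\big[p_i\ln p_i+(1-p_i)\ln(1-p_i)\big],$$
$$S_L^{(\alpha)}=\frac1{1-\alpha}\sum_i\ln\big(p_i^\alpha+(1-p_i)^\alpha\big),\qquad \mathcal V_L=\sum_ip_i(1-p_i).$$

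**Theorem 1.** *If $\sigma>0$, then*
$$\mathbb ES_L=\frac{\ln2}{3}\ln L+O(1),\qquad \frac{S_L}{\ln L}\to\frac{\ln 2}3\quad\text{in }L^1(\mathbb P).$$
*Moreover, $\mathbb E|S_L-4\ln2\,\mathcal V_L|$ is bounded in $L$, and so is $\mathbb E|S_L-S_L^{(\alpha)}|$ for each $\alpha\in[\frac12,\infty)\setminus\{1\}$.*

**Theorem 2.** *If $\sigma>0$, then as $E\downarrow0$,*
$$\mathcal N(E):=\mathbb E\operatorname{Tr}\chi_11_{[-E,E]}(H)=\frac{\sigma^2}{\ln^2E}\big(1+O(|\ln E|^{-0.04})\big).$$

**Proposition 3.** *Suppose the semigroup generated by the support of $T_1$ contains a matrix $M$ such that no eigenvalue of $\wedge^kM$ has the same modulus as an eigenvalue of $\wedge^{k-1}M$. Then $\sigma>0$.*

For $m=1$ the condition says that $|T_1|$ is not a.s. equal to $1$. It also holds if the support has nonempty interior in $GL_m(\mathbb R)$ or $GL_m(\mathbb C)$: multiply an interior point by a generic scalar near $1$. In that case the exponents are simple [GM]. If in addition $A_0,B_0$ are i.i.d., the exponents are symmetric about $0$, so both theorems apply for every odd $m$.

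**Corollary 4.** *Let $(J_n,h_n)$ be i.i.d. pairs of bounded positive variables with a finite negative moment. Take ground states as limits over open chains of even length. The mean entropy of $L$ consecutive spins is:*

1. *$\frac{\ln2}3\ln L+O(1)$ for $\sum J_n(\sigma^x_{n-1}\sigma^x_n+\sigma^y_{n-1}\sigma^y_n)$, if $J_0$ is not constant;*
2. *$\frac{\ln2}6\ln L+O(1)$ for $-\sum (J_n\sigma^x_{n-1}\sigma^x_n+h_n\sigma^z_n)$, if $\ln(J_0/h_0)$ is centred and not constant.*

*Proof.* By Theorem 2, $\ker H=0$ a.s., so the finite-volume Fermi projections converge strongly. The Jordan–Wigner transformation turns the XX chain into the case $m=1$, with two spins per site. Adding one spin changes the entropy by at most $\ln2$.

For the Ising chain take $A_n=h_n$ and $B_n=J_n$. The Majorana covariance matrix is then the polar part of $D$, and the block entropy equals $S_L/2$ [IJ]. ∎

The interacting Heisenberg chain, also discussed in [RM], is not treated here.

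### Method

Bolthausen and Goldsheid [BG] showed that a random walk on a strip has a scalar potential, the logarithm of the norm of a matrix product. Contraction gives an invariance principle for this potential. Zero variance makes it a coboundary, which forces an algebraic identity on constant environments.

Section 2 follows this scheme. Our matrices are not positive and the critical exponent need not be the top one, so our potential is the logarithm of a ratio of two norms. We then show that each energy scale contributes $\ln2$ to the entropy for every zero of an explicit function of the potential.

The link between small eigenvalues and Brownian extrema appears in [LMF, BF]. The rate $1/3$ in Lemma 10 was found for Sinai's walk in [LMF] and proved by Cheliotis [C]. We derive the version we need directly.

## 2. The potential

Call a nonnegative random variable *tame* if it has an exponential tail. The letter $X$ denotes a tame variable that may change from line to line. Constants $C,c>0$ are deterministic.

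**Lemma 5.** *For every $\epsilon>0$ there are $C,c$ such that, for all $i$, $n\ge1$ and $u\ge0$,*
$$\mathbb P\big(|\ln s_i(T(n,0))-n\gamma_i|>\epsilon n+u\big)\le Ce^{-c(n+u)}.$$

*Proof.* Taking exterior powers, it suffices to treat the norm of a real i.i.d. product $M^{(n)}$ with top exponent $\lambda$. We use two standard facts ([FK]; [BL, Part A, Ch. III]). First, in a block triangular form with irreducible diagonal blocks, some diagonal block $\bar M^{(n)}$ has top exponent $\lambda$. Second, by irreducibility, $n^{-1}\mathbb E\ln|\bar M^{(n)}x|\to\lambda$ uniformly over unit vectors $x$.

Fix $r$ large. By (A1) and Taylor expansion, for small $\theta>0$,
$$\mathbb E\|M^{(r)}\|^\theta\le e^{\theta r(\lambda+\epsilon/2)},\qquad \sup_{|x|=1}\mathbb E|\bar M^{(r)}x|^{-\theta}\le e^{-\theta r(\lambda-\epsilon/2)}.$$
Iterate over independent blocks of length $r$ and apply Markov's inequality. ∎

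We use this to make the Oseledets splitting quantitative, in the spirit of [GS].

**Lemma 6.** *There are vectors $f_n,g_n$, matrices $Y(n,j)$, a real process $V_n$ with $V_0=0$, and a stationary sequence of tame variables $X_n$ with the following properties.*

*(a) $Df=0$ and $D^*g=0$. The kernel $G(n,j)=Y(n,j)-f_ng_j^*1_{n<j}$ satisfies $DG=GD=1$ as infinite matrices.*

*(b) $\|Y(n,j)\|\le e^{X_n+X_j-c|n-j|}$.*

*(c) $|\ln|f_n|-V_n|+|\ln|g_n|+V_n|\le X_0+X_n$. For $n\geq0$, $|V_n-\ln s_k(T(n,0))|\le X_0$.*

*(d) The increments $\xi_n=V_n-V_{n-1}$ are stationary centred functions of $\omega_{\le n}$, with $|\xi_n|\le X_n$. For each $p<\infty$, the norm $\|\xi_n-\mathbb E[\xi_n\mid\omega_{n-r},\dots,\omega_n]\|_p$ decays exponentially in $r$.*

*Proof.* Fix $i\in\{k-1,k\}$. Let $E_n^+$ be the Oseledets space of the top $i$ exponents and $E_n^-$ that of the remaining ones. They depend on $\omega_{\le n}$ and $\omega_{>n}$ respectively. Let $\Pi_n^i$ project onto $E_n^+$ along $E_n^-$. Let $a_n^i$ and $b_n^i$ be unit $i$-vectors representing $E_n^+$ and $(E_n^-)^\perp$. The next two steps are trivial for $i\in\{0,m\}$. Otherwise put $\Delta=\gamma_i-\gamma_{i+1}>0$.

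*Contraction.* Fix $\epsilon$ small. By Lemma 5, simultaneously for all $n$, the log singular values of $T(n,0)$, $T(0,-n)$ and $T(n,-n)$ are within $X+\epsilon n$ of their Lyapunov values. Also $\ln\|T_{\pm n}^{\pm1}\|\le X+\epsilon n$.

The span of the $m-i$ least expanded singular directions of $T(n,0)$ converges to $E_0^-$. Between $n$ and $n+1$ it moves by at most
$$\|T_{n+1}\|\,s_{i+1}(T(n,0))/s_i(T(n+1,0))\le e^{X-\Delta n/2}.$$
The same argument applies to $T(0,-n)^*$. Hence, for some unit vectors $a',b'$ depending on $n$,
$$\frac{\wedge^iT(n,0)}{\|\wedge^iT(n,0)\|}=a'(b_0^i)^*+O(e^{X-\Delta n/2}),\qquad \frac{\wedge^iT(0,-n)}{\|\wedge^iT(0,-n)\|}=a_0^i(b')^*+O(e^{X-\Delta n/2}).\tag{1}$$

*Angles.* The product of the two left sides has norm at least $e^{-X-\Delta n/4}$. Taking $n=\lceil C(X+1)\rceil$ shows that $-\ln|\langle b_0^i,a_0^i\rangle|$ is tame. The modulus of this inner product is the product of the cosines of the principal angles between $E_0^+$ and $(E_0^-)^\perp$. Therefore $\|\Pi_0^i\|,\|1-\Pi_0^i\|\le e^X$. Moreover,
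$$e^{-X}\le\frac{|\wedge^iT(n,0)a_0^i|}{\|\wedge^iT(n,0)\|}\ \longrightarrow\ |\langle b_0^i,a_0^i\rangle|.\tag{2}$$
The lower bound follows from (1) for $n\ge C(X+1)$. For smaller $n$, the ratio is at least $(s_m/s_1)^i\geq e^{-C(X+n)}$.

*The kernel.* The projection $\Pi_n^c=\Pi_n^k-\Pi_n^{k-1}$ has rank one. Choose a unit vector $f_0$ in the range of $\Pi_0^c$. Define $f_n=T(n,0)f_0$, define $g_n$ by $f_ng_n^*=\Pi_n^cA_n^{-1}$, and put
$$Y(n,j)=\begin{cases}T(n,j)(1-\Pi_j^k)A_j^{-1},&n\ge j,\\-T(n,j)\Pi_j^{k-1}A_j^{-1},&n<j.\end{cases}$$
Then (a) follows by substitution, using $T(n,j)\Pi_j^i=\Pi_n^iT(n,j)$.

For $i=k<m$ and a unit vector $x\in E_0^-$, (2) gives
$$\frac{|T(n,0)x|}{\|1-\Pi_n^k\|}\le\operatorname{dist}(T(n,0)x,E_n^+)=\frac{|\wedge^{k+1}T(n,0)(a_0^k\wedge x)|}{|\wedge^kT(n,0)a_0^k|}\le e^Xs_{k+1}(T(n,0)).$$
Since $\gamma_{k+1}<0$, this proves (b) for $n\ge j$. For $n<j$, apply the same argument to the sequence $T_{1-n}^{-1}$.

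*The potential.* Define
$$V_n=\ln\frac{|\wedge^kT(n,0)a_0^k|}{|\wedge^{k-1}T(n,0)a_0^{k-1}|}=\ln\frac{\operatorname{dist}(f_n,\operatorname{ran}\Pi_n^{k-1})}{\operatorname{dist}(f_0,\operatorname{ran}\Pi_0^{k-1})}.$$
The distance in the numerator lies between $|f_n|/\|\Pi_n^c\|$ and $|f_n|$. Also $|f_n||g_n|=\|\Pi_n^cA_n^{-1}\|$. With (2), this gives (c) and $\mathbb E\xi_n=\gamma_k=0$.

Finally, $\xi_n=\ln|\wedge^kT_na_{n-1}^k|-\ln|\wedge^{k-1}T_na_{n-1}^{k-1}|$. As a function of the two unit vectors, this is bounded by $X$ and is $e^X$-Lipschitz. By (1), these vectors are, up to phase, within $e^{X-cr}$ of functions of the preceding $r$ matrices. The resulting error $\min(X,e^{X-cr})$ is exponentially small in every $L^p$. This proves (d). ∎

By (d), the covariances of the $\xi_n$ decay exponentially. Thus $\mathbb EV_n^2=\sigma^2n+O(1)$, and by (c) this $\sigma$ is the one in Section 1.

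**Lemma 7.** *If $\sigma>0$, then on an extended probability space there is a two-sided Brownian motion $W$ with variance $\sigma^2$ such that, for every $p$,*
$$\mathbb P\Big(\max_{|n|\le N}|V_n-W_n|>N^{3/7}\Big)=O(N^{-p}).$$

*Proof.* Write $\xi_n$ as the sum over $r\ge0$ of $\mathbb E[\xi_n|\omega_{\ge n-r}]-\mathbb E[\xi_n|\omega_{>n-r}]$. For fixed $r$ these are reverse martingale differences in $n$. Burkholder's inequality and (d) give $\|V_n\|_p\le C_p\sqrt n$.

Let $I_i=((i-1)^3,i^3]$ and $\bar\xi_i=\mathbb E[\sum_{n\in I_i}\xi_n\mid\omega_{I_i}]$. These variables are independent and centred. By (d) they differ from the block sums by $O(1)$ in each $L^p$. By orthogonality their variances are $\sigma^2|I_i|+O(1)$.

Skorokhod embedding gives $\bar\xi_1+\dots+\bar\xi_i=W(\varrho_1+\dots+\varrho_i)$, where the $\varrho_i$ are independent, $\mathbb E\varrho_i=|I_i|+O(1)$ and $\|\varrho_i\|_p\le C_p|I_i|$. For $i\le N^{1/3}+1$ it follows that
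$$\|\varrho_1+\dots+\varrho_i-i^3\|_p=O(N^{5/6}).$$
The accumulated block errors, and each increment of $V$ or $W$ inside a block, are $O(N^{1/3})$ in $L^p$.

Markov's inequality, a union bound and the Brownian modulus of continuity now bound the total error by $N^{5/12+\epsilon}$, outside an event of probability $O(N^{-p})$ for every $p$. Note that $5/12<3/7$. The mirror-image blocks on the negative axis give an independent family, which is treated in the same way. ∎

**Proof of Proposition 3.** Suppose $\sigma=0$. Then $V_n$ is bounded in $L^2$, so $\xi_n=\Phi_n-\Phi_{n-1}$, where $\Phi_n$ is a stationary $L^2$ function of $\omega_{\le n}$. (Take for $\Phi_0$ a weak limit of Cesàro means of $-V_{-n}$.) By (2),
$$\Phi_n-\ln s_k(T(n,0))\longrightarrow\beta_0:=\Phi_0+\ln|\langle b_0^k,a_0^k\rangle|-\ln|\langle b_0^{k-1},a_0^{k-1}\rangle|.$$
Since $\Phi_n-\mathbb E[\Phi_n|\omega_{>0}]\to0$ in $L^2$, the variable $\beta_0$ depends only on $\omega_{>0}$. Let $\beta_r$ be its shift. For $M=T(r,0)$, the identity $V_r=\Phi_r-\Phi_0$ becomes
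$$|\langle b_r^k,\wedge^kMa_0^k\rangle|=e^{\beta_r-\Phi_0}|\langle b_r^{k-1},\wedge^{k-1}Ma_0^{k-1}\rangle|.$$
Here $(a_0,\Phi_0)$, $M$ and $(b_r,\beta_r)$ are independent. By stationarity, Fubini's theorem and continuity, the identity with $(b_0,\beta_0)$ in place of $(b_r,\beta_r)$ holds a.s. for all $M$ in the semigroup.

Apply it to the powers $M^n$. Both inner products are exponential polynomials in $n$ that are nonzero at $n=0$. The upper limits of the $n$-th roots of their moduli are therefore moduli of eigenvalues of $\wedge^kM$ and $\wedge^{k-1}M$ respectively. These limits are equal, which contradicts the hypothesis. ∎

## 3. Reduction to a scalar problem

From now on $\sigma>0$. For a large scale $\Gamma$ put
$$N=\lceil\Gamma^{2.1}\rceil,\qquad\kappa=\Gamma^{0.95},\qquad\delta=\Gamma^{0.96}.$$
Write $u\lesssim v$, or $u=\tilde O(v)$, if the norm of $u$ is at most $e^{C\kappa}v$. Write $\approx$ for two-sided bounds. This notation absorbs powers of $N$. *Negligible* means $O(\Gamma^{-p})$ for every $p$; in particular $\tilde O(e^{-\delta/2})$ is negligible.

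Let $\mathcal R_\Gamma$ be the event that the following hold for all integers $n,j$ and reals $x,y$ in $[-3N,3N]$:

- $|\ln|f_n|-W_n|\le\kappa$ and $|\ln|g_n|+W_n|\le\kappa$;
- $\|Y(n,j)\|\le e^{\kappa-c|n-j|}$ and $|W_x-W_y|\le\kappa+c|x-y|$, with $c$ from Lemma 6(b);
- $W$ oscillates by more than $3\Gamma$ on every subinterval of length $N/4$.

By Lemmas 6 and 7 and elementary Brownian estimates, $\mathbb P(\mathcal R_\Gamma^c)$ is negligible. On $\mathcal R_\Gamma$,
$$\|Y(n,j)\|\lesssim e^{-|W_n-W_j|}.\tag{3}$$
Moving a position by $O(1)$ changes $e^{W}$ by a factor $\approx1$. We therefore round real positions to integers without comment.

**Lemma 8.** *On $\mathcal R_\Gamma$ there are bounded linear functionals $\theta_n,\vartheta_n$ of $\Psi=(\psi,\varphi)$ with the following properties. Put $d=\|H\Psi\|+e^{-2\Gamma}\|\Psi\|$. For $|n|\le N$,*
$$\psi_n=\theta_nf_n+\tilde O(d),\qquad|\theta_n-\theta_{n-1}|\lesssim e^{-W_n}d,$$
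$$\varphi_n=\vartheta_ng_n+\tilde O(d),\qquad|\vartheta_n-\vartheta_{n-1}|\lesssim e^{W_n}d.$$

*Proof.* Let $\hat\psi$ be $\psi$ cut off to $[-2N,2N]$, and put $\theta_n=-\sum_{j>n}g_j^*(D\hat\psi)_j$. Then $\theta_n-\theta_{n-1}=g_n^*(D\psi)_n$. Since $GD=1$, we have $\psi_n=\theta_nf_n+(YD\hat\psi)_n$. The boundary terms of $D\hat\psi$ contribute $\tilde O(e^{-cN}\|\Psi\|)$ to the last term, and the rest contributes $\tilde O(\|D\psi\|)$. For $\varphi$, use $G^*D^*=1$. ∎

Summing the increments over the interval $I$ between $n$ and $p$ gives
$$\begin{aligned}|\psi_n|&\lesssim e^{W_n}|\theta_p|+e^{W_n-\min_IW}d,&\qquad|\theta_p|&\lesssim e^{-W_p}\|\Psi\|,\\|\varphi_n|&\lesssim e^{-W_n}|\vartheta_p|+e^{\max_IW-W_n}d,&|\vartheta_p|&\lesssim e^{W_p}\|\Psi\|.\end{aligned}\tag{4}$$

## 4. Counting low-energy states

We use the Brownian extrema of Neveu and Pitman [NP]. Fix $h>0$ and put $t_0=y_0=0$. For even $i$, let $t_{i+1}$ be the first time after $t_i$ at which $W$ is $h$ above its minimum since $t_i$. Let $y_{i+1}$ be the location of that minimum. For odd $i$, use a fall of $h$ from the maximum instead.

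On $[y_i,y_{i+1}]$ there is no rise larger than $h$ if $i$ is even, and no fall larger than $h$ if $i$ is odd. For $i\ge1$ we have $|W_{y_{i+1}}-W_{y_i}|\ge h$.

The increments of $(t_i)$ are i.i.d. hitting times of $h$ by reflected Brownian motion, with mean $h^2/\sigma^2$. By renewal theory and scaling, $\nu_h(x)=\#\{i\ge1:t_i\le x\}$ satisfies
$$\mathbb E\nu_h(x)=\sigma^2x/h^2+O(1),\qquad\|\nu_h(x)\|_p\le C_p(1+x/h^2).\tag{5}$$

**Lemma 9.** *On $\mathcal R_\Gamma$, for $1\le x\le N$, there is a subspace of codimension at most $\nu_h(x)+4$ on which $\|\chi_x\Psi\|\lesssim e^hd$.*

*Proof.* At most $\nu_h(x)+2$ of the points $y_i$ lie in $[0,x]$. Impose $\theta_{y_i}=0$ at the even ones, $\vartheta_{y_i}=0$ at the odd ones, and $\theta_x=\vartheta_x=0$. Now apply (4) on each piece $[y_i,y_{i+1}]\cap[0,x]$. For even $i$, take $p$ to be the left endpoint for $\psi$ and the right endpoint for $\varphi$. For odd $i$, do the reverse. ∎

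**Proof of Theorem 2.** Let $K$ count the eigenvalues in $[-e^{-\Gamma},e^{-\Gamma}]$ of $H$ restricted to $[1,N]$. Cutting a bond is a perturbation of rank $2m$, so $\mathbb EK=N\mathcal N(e^{-\Gamma})+O(1)$. We bound $K$ on $\mathcal R_\Gamma$.

Take a vector in the corresponding spectral subspace that vanishes at the sites $1$ and $N$. It has $d\le2e^{-\Gamma}\|\Psi\|$. If it also lies in the subspace of Lemma 9 with $h=\Gamma-\delta$ and $x=N$, then $\|\Psi\|\lesssim e^{-\delta}\|\Psi\|$, so $\Psi=0$. Hence $K\le\nu_{\Gamma-\delta}(N)+C$.

Next take $h=\Gamma+\delta$ and $2\le i<\nu_h(N)$. Restrict $(f,0)$ for even $i$, or $(0,g)$ for odd $i$, to $[y_{i-1}+2,y_{i+1}-2]$. These vectors are orthogonal, and so are their images under $H$. The images consist of boundary terms only, so $\|H\Psi\|\lesssim e^{-h}\|\Psi\|$ on their span. By the min–max principle, $K\ge\nu_{\Gamma+\delta}(N)-2$.

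Since $K\le2mN$ always, (5) gives $\mathcal N(e^{-\Gamma})=\sigma^2\Gamma^{-2}(1+O(\delta/\Gamma))+O(1/N)$. ∎

## 5. A Brownian computation

Consider the two independent paths $y\mapsto W_{\pm y}$, $y\ge0$. Let $\tau^\pm(t)$ be the first time at which the range (maximum minus minimum) of the path equals $t$. Let $M^\pm(t)$ be its maximum up to that time, so that its minimum is $M^\pm(t)-t$.

Say that the path is *up* at $t$ if it is at its maximum at time $\tau^\pm(t)$, and *down* otherwise. The function $M^\pm$ is continuous and piecewise linear, with slope $1$ when the path is up and $0$ when it is down. Each change of direction requires a traversal of the whole range. By the strong Markov property and scaling, the number of changes in $[\Gamma,2\Gamma]$ therefore has a geometric tail, uniformly in $\Gamma$.

Define the 1-Lipschitz function $Z$ and its number of zeros by
$$Z(t)=M^+(t)-M^-(t),\qquad n_\Gamma=\#\{t\in[\Gamma,2\Gamma]:Z(t)=0\}.$$

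In this section $\delta\in(0,\Gamma/100]$ is arbitrary. Call a path *steady at $t$* if, during $[\tau(t-2\delta),\tau(t+2\delta)]$, it stays within $\Gamma/2$ of its value at $\tau(t-2\delta)$. Let $\mathcal G_\Gamma$ be the event that

- $|Z(\Gamma)|>\delta$ and $|Z(2\Gamma)|>\delta$, and
- both paths are steady at every $t\in(\Gamma+\delta\mathbb Z)\cap[\Gamma,2\Gamma]$ with $|Z(t-2\delta)|\le4\delta$.

**Lemma 10.** *(a) $\mathbb P(\mathcal G_\Gamma^c)\le C\delta/\Gamma$.*

*(b) On $\mathcal G_\Gamma$, the set $\{|Z|\le\delta\}\cap[\Gamma,2\Gamma]$ is a disjoint union of intervals $[\zeta-\delta,\zeta+\delta]$, on each of which $Z(t)=\pm(t-\zeta)$. Both paths are steady at a point within $\delta$ of each $\zeta$.*

*(c) $\mathbb En_\Gamma=\frac13\ln2$ and $\mathbb En_\Gamma^2\le C$.*

*Proof.* By gambler's ruin, $\mathbb P(M^\pm(t)>a)=(t-a)/t$. So $M^\pm(t)$ is uniform on $[0,t]$, and $\mathbb P(|Z(t)|\le4\delta)\le8\delta/t$. Given both paths up to $\tau^\pm(t-2\delta)$, each fails to be steady at $t$ with probability at most $8\delta/\Gamma$, again by gambler's ruin. Summing over $O(\Gamma/\delta)$ grid points gives (a).

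If $|Z(t)|\le\delta$, then a grid point $t'$ within $\delta$ of $t$ has $|Z(t'-2\delta)|\le4\delta$. On $\mathcal G_\Gamma$ both paths are steady at $t'$, so $Z$ is linear on $[t-\delta,t+\delta]$. Thus $Z$ is linear near each component of $\{|Z|\le\delta\}$. Its slope is nonzero there, because the component contains neither $\Gamma$ nor $2\Gamma$. This proves (b).

For smooth $F$, differentiate $\mathbb EF(M^\pm(t))=t^{-1}\int_0^tF$ in $t$. This gives
$$\mathbb E[F'(M^\pm(t));\text{up}]=t^{-2}\int_0^taF'(a)\,da.$$
So $M^\pm(t)$ has density $a/t^2$ on the event "up" and $(t-a)/t^2$ on the event "down".

The quantity $\frac1{2\delta}\int_\Gamma^{2\Gamma}1_{|Z|\le\delta}|Z'|\,dt$ equals $n_\Gamma$ on $\mathcal G_\Gamma$, and is always at most the number of linear pieces of $Z$. Also $|Z'|=1$ exactly when the two directions differ. Letting $\delta\to0$ gives the second moment bound and, by dominated convergence,
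$$\mathbb En_\Gamma=\int_\Gamma^{2\Gamma}2\int_0^t\frac{a(t-a)}{t^4}\,da\,dt=\int_\Gamma^{2\Gamma}\frac{dt}{3t}.\qquad∎$$

## 6. One energy scale at one cut

Return to $\delta=\Gamma^{0.96}$. Let $\chi$ project onto the sites $n\ge1$. Put
$$\eta=e^{-t},\qquad R_t=\eta(H-i\eta)^{-1},\qquad U_\Gamma=\frac2\pi\int_\Gamma^{2\Gamma}\frac{\eta H}{H^2+\eta^2}\,dt.$$
The integrand is $\operatorname{Re}R_t$. We have $\|R_t\|\le1$, $\|HR_t\|\le\eta$, $\|U_\Gamma\|\le1$ and $\|HU_\Gamma\|\le e^{-\Gamma}$. With $U_*$ the corresponding integral over $t\le1$, there is a strongly convergent decomposition
$$U:=\operatorname{sgn}H=U_*+\sum_{\Gamma=1,2,4,\dots}U_\Gamma.\tag{6}$$
From now on $\Gamma$ is a power of $2$.

The commutator $[\chi,R_t]=e^tR_t[H,\chi]R_t$ has rank at most $2m$ and norm at most $\min(2,Ce^t)$. In trace norm, therefore,
$$\|[\chi,U_*]\|_1\le C,\qquad\|[\chi,U_\Gamma]\|_1\le C\Gamma.\tag{7}$$
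For unit vectors $w,w'$, write $R_tw=(\psi,\varphi)$ and $R_t^*w'=(\psi',\varphi')$. Then
$$|\langle w',[\chi,R_t]w\rangle|\le Ce^t\big(|\psi_0||\varphi_1'|+|\varphi_1||\psi_0'|\big).\tag{8}$$
For $t\in[\Gamma,2\Gamma]$, both $R_tw$ and $R_t^*w'$ have $d\le2\eta$.

**Lemma 11.** *On $\mathcal R_\Gamma$, $\|[\chi,R_t]\|_1\lesssim e^{-|Z(t)|}$ for $t\in[\Gamma,2\Gamma]$. The same holds for the cut after any site $x\in[0,N/2]$, with $Z$ defined from $W_{x+\cdot}-W_x$.*

*Proof.* Stop either path at $\tau^\pm(t)$. Apply (4) with $p$ at its maximum for $\psi$, and at its minimum for $\varphi$. For both signs this gives
$$|\psi_0|,|\psi_0'|\lesssim e^{-M^\pm(t)},\qquad|\varphi_1|,|\varphi_1'|\lesssim e^{M^\pm(t)-t}.$$
Use the larger of $M^\pm(t)$ in the first bound and the smaller in the second, and insert them in (8). The proof at $x$ is identical. ∎

The next lemma shows that each zero of $Z$ corresponds to one maximally entangled pair across the cut.

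**Lemma 12.** *On $\mathcal R_\Gamma\cap\mathcal G_\Gamma$, let $\zeta\in[\Gamma,2\Gamma]$ be a zero of $Z$. There are a number $s\approx e^{-\zeta}$ and unit vectors $\mathbf e,\mathbf e'$, supported in $[-\tau^-(2\Gamma),0]$ and $[1,\tau^+(2\Gamma)+1]$ respectively, with the following properties.*

*(a) Put $\mathbf e_\pm=(\mathbf e\pm\mathbf e')/\sqrt2$. If $|F|\le1$ and $|F(x)-F(\pm s)|\le2|x\mp s|/s$ for all $x$, then*
$$F(H)\mathbf e_\pm=F(\pm s)\mathbf e_\pm+\tilde O(e^{-\delta}).$$

*(b) For $|t-\zeta|\le\delta/2$, in trace norm,*
$$[\chi,\operatorname{Re}R_t]=\frac{\eta s}{s^2+\eta^2}\big(\mathbf e'\mathbf e^*-\mathbf e\,\mathbf e'^*\big)+\tilde O(e^{-\delta/2}).$$

*Proof.* Suppose $Z'(\zeta)=1$, so the right path is up and the left path is down. In the other case, exchange left and right and use the inverse $G+fg^*$ in place of $G$. This changes only the sign of $\mathbf e'$.

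Put $a=M^\pm(\zeta)$ and $b=\zeta-a$. Define
$$l'=-\tau^-(\zeta+\delta),\quad l=-\tau^-(\zeta-\delta),\quad r=\tau^+(\zeta-\delta),\quad r'=\tau^+(\zeta+\delta).$$
Lemma 10(b) gives the following description of $W$. Steadiness is used for the first and last rows.

| Interval | Bounds on $W$ | Value attained |
|---|---|---|
| $[l',l]$ | $-b-\delta\le W\le a-\delta$ | $W_{l'}=-b-\delta$ |
| $[l,0]$ | $-b+\delta\le W\le a$ | $\max W=a$ |
| $[0,r]$ | $-b\le W\le a-\delta$ | $\min W=-b$ |
| $[r,r']$ | $-b+\delta\le W\le a+\delta$ | $W_{r'}=a+\delta$ |

In particular $a,b\ge\delta$. Write $f1_{[l,0]}=\alpha v$ and $g1_{[1,\lceil r\rceil]}=\beta u$, with unit vectors $v,u$ and positive numbers $\alpha\approx e^a$, $\beta\approx e^b$. Set
$$s=(\alpha\beta)^{-1},\qquad\mathbf e=(v,0),\qquad\mathbf e'=(0,-u).$$

*Proof of (a).* Consider
$$(Gu)_n=(Yu)_n-f_n\sum_{j>n}g_j^*u_j.$$
The sum equals $\beta$ for $n\le0$, always lies in $[0,\beta]$, and vanishes for $n\ge\lceil r\rceil$. By the first and third rows of the table, the vector $\tilde v=-s1_{[l',r']}Gu$ equals $v+\tilde O(e^{-\delta})$.

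At sites adjacent to $l'$ or $r'$, (3) and the table give $|(Yu)_n|\lesssim e^{-\delta}$. Near $l'$ we also have $\beta|f_n|\lesssim e^{-\delta}$. So the cutoff creates boundary terms of size $\tilde O(se^{-\delta})$. Since $DG=1$,
$$D\tilde v=-su+\tilde O(se^{-\delta}).$$

Likewise, $(G^*v)_j=(Y^*v)_j-g_j\sum_{n<j}f_n^*v_n$. This sum equals $\alpha$ for $j\ge1$, lies in $[0,\alpha]$, and vanishes for $j\le l$. Using the second and fourth rows, the vector $\tilde u=-s1_{[l',r']}G^*v$ satisfies
$$\tilde u=u+\tilde O(e^{-\delta}),\qquad D^*\tilde u=-sv+\tilde O(se^{-\delta}).$$
Hence $\tilde{\mathbf e}_\pm=(\tilde v,\mp\tilde u)/\sqrt2$ is within $\tilde O(e^{-\delta})$ of $\mathbf e_\pm$, and $\|(H\mp s)\tilde{\mathbf e}_\pm\|\lesssim se^{-\delta}$. The spectral theorem gives (a).

*Proof of (b).* Let $\Pi$ be the orthogonal projection onto the span of $\mathbf e$ and $\mathbf e'$. It commutes with $\chi$. Part (a) applies to $F(x)=\eta/(x\mp i\eta)$. It determines $R_t\Pi$ and $R_t^*\Pi$, and hence $[\chi,R_t]\Pi=[\chi,R_t\Pi]$, up to $\tilde O(e^{-\delta})$.

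Now take $w$ in (8) with $\Pi w=0$. Then $|\langle v,\psi\rangle|=|\langle R_t^*\mathbf e,w\rangle|\lesssim e^{-\delta}$. On $[l,0]$, Lemma 8 gives $|\theta_n-\theta_0|\lesssim\eta e^{b-\delta}$. Therefore
$$\langle v,\psi\rangle=\alpha\theta_0+\tilde O(\alpha\eta e^{b-\delta}).$$
Solving for $\theta_0$, and arguing in the same way with $u$ and $\varphi$, we get
$$|\psi_0|\lesssim e^{-a-\delta}(1+e^{\zeta-t}),\qquad|\varphi_1|\lesssim e^{-b-\delta}(1+e^{\zeta-t}).$$
For arbitrary $w'$, (4) gives $|\psi_0'|\lesssim e^{-a}+\eta e^{b-\delta}\lesssim e^{-a}$, and similarly $|\varphi_1'|\lesssim e^{-b}$. So (8) yields
$$\|[\chi,R_t](1-\Pi)\|\lesssim e^{-\delta}(e^{t-\zeta}+1)\lesssim e^{-\delta/2}.$$
Thus, up to $\tilde O(e^{-\delta/2})$, the operator $[\chi,R_t]$ is the commutator of $\chi$ with $\sum_\pm\frac{\eta}{\pm s-i\eta}\mathbf e_\pm\mathbf e_\pm^*$. The error has bounded rank, so the estimate holds in trace norm. Combining it with its adjoint gives (b). ∎

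We also need a bound for exceptional environments. Apply Lemma 9 with $h=\Gamma/2$ to vectors $\Psi=U_\Gamma w$. On $\mathcal R_\Gamma$, for $x\le N$, it shows that
$$\text{all but }\nu_{\Gamma/2}(x)+4\text{ singular values of }\chi_xU_\Gamma\text{ are }\tilde O(e^{-\Gamma/2}).\tag{9}$$
The rank is at most $2mN$, so the sum of these small singular values is negligible.

**Proposition 13.** $\ \mathbb E\big(\tfrac12\|[\chi,U_\Gamma]\|_1-n_\Gamma\big)_+\le C\Gamma^{-0.02}$.

*Proof.* By (7) we may assume that $\Gamma$ is large. On $\mathcal R_\Gamma\cap\mathcal G_\Gamma$, use Lemma 12(b) within $\delta/2$ of each zero. Elsewhere $|Z|\ge\delta/2$, and we use Lemma 11. Since $\frac2\pi\int_{\mathbb R}\frac{\eta s}{s^2+\eta^2}dt=1$, the quantity $\frac12\|[\chi,U_\Gamma]\|_1$ exceeds $n_\Gamma$ by at most a negligible amount.

To treat $\mathcal G_\Gamma^c$, we move the cut. Let $x=2j\Gamma^2$, where $j\ge1$ is the first index such that
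$$|W_{x+y}-W_x-3y/\Gamma|\le\Gamma/8\quad\text{for all }|y|\le\Gamma^2.$$
The index $j$ is geometric, with parameter independent of $\Gamma$. So $\mathbb P(x>N/2)$ is negligible, and $\mathbb E\nu_{\Gamma/2}(x)^2\le C$ by (5) and Cauchy–Schwarz.

At the cut $x$ we have $Z\ge3\Gamma/4$ on $[\Gamma,2\Gamma]$. Write $\chi=\chi_x+(\chi-\chi_x)$. Use (9) for the first term and Lemma 11 for the second. On $\mathcal R_\Gamma\cap\{x\le N/2\}$ this gives
$$\tfrac12\|[\chi,U_\Gamma]\|_1\le\nu_{\Gamma/2}(x)+5.$$
The part of this event outside $\mathcal G_\Gamma$ therefore contributes at most $C\,\mathbb P(\mathcal G_\Gamma^c)^{1/2}\le C\Gamma^{-0.02}$. The remaining event has negligible probability, and there we use (7). ∎

## 7. Proof of Theorem 1

By Theorem 2, almost surely $U^2=1$ and $1_{(-\infty,0)}(H)=(1-U)/2$. Put $Q=[\chi_L,U]$ and $c_i=2\sqrt{p_i(1-p_i)}\in[0,1]$. Since
$$\chi_LU(1-\chi_L)U\chi_L=\chi_L-(\chi_LU\chi_L)^2,$$
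the nonzero singular values of $Q$ are the nonzero $c_i$, each taken twice. The binary entropy of $p_i$ lies between $c_i^2\ln2$ and $c_i\ln2$ [T]. With $\|\cdot\|_2$ the Hilbert–Schmidt norm, this gives
$$\tfrac12\|Q\|_2^2=\sum_ic_i^2\le\frac{S_L}{\ln2}\le\sum_ic_i=\tfrac12\|Q\|_1.\tag{10}$$

Apply Lemma 7 also to the environment shifted by $L$, and let $n_\Gamma'$ be the resulting zero counts. We need no independence between the two couplings. Put
$$\mathfrak n_L=\sum_{\Gamma\le\sqrt L}(n_\Gamma+n_\Gamma').$$
The sum has $\frac12\log_2L+O(1)$ terms, so Lemma 10(c) gives
$$\mathbb E\mathfrak n_L=\tfrac13\ln L+O(1).\tag{11}$$

**Upper bound.** Insert (6) in $Q$. The projection $\chi_L$ is a difference of two half-line projections. So (7) handles $U_*$, and Proposition 13 handles the scales $\Gamma\le\sqrt L$, with summable errors.

For $\Gamma>\sqrt L$, (9) gives on $\mathcal R_\Gamma$, up to a negligible error,
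$$\tfrac12\|[\chi_L,U_\Gamma]\|_1\le\|\chi_LU_\Gamma\|_1\le(\nu_{\Gamma/2}(L)+4)^{1/2}\|\chi_LU_\Gamma\|_2.$$
By stationarity and Theorem 2,
$$\mathbb E\|\chi_LU_\Gamma\|_2^2\le L\big(\mathcal N(e^{-\Gamma/2})+2me^{-\Gamma}\big)\le CL/\Gamma^2.$$
Use Cauchy–Schwarz and (5) on $\mathcal R_\Gamma$, and (7) off it. The mean contribution of this scale is then at most $C\sqrt L/\Gamma$, which has a bounded sum over dyadic $\Gamma>\sqrt L$. Hence
$$\tfrac12\|Q\|_1\le\mathfrak n_L+\rho_L,\qquad\rho_L\ge0,\quad\mathbb E\rho_L\le C.\tag{12}$$

**Lower bound.** Let $P_\Gamma$ be the spectral projection of $|H|$ onto $(e^{-2\Gamma},e^{-\Gamma}]$. Then $\|Q\|_2^2\ge\sum_\Gamma\|QP_\Gamma\|_2^2$.

Fix a large $\Gamma\le\sqrt L$. Consider the event that, at both cuts, $\mathcal R_\Gamma\cap\mathcal G_\Gamma$ holds and $\tau^\pm(2\Gamma)\le L/3$. Its complement has probability at most $C(\Gamma^{-0.04}+\Gamma^2/L)$. On this event, Lemma 12 supplies $2(n_\Gamma+n_\Gamma')=O(\Gamma)$ vectors $\mathbf e_\pm$. Up to negligible errors, they have three properties.

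1. *They lie in the range of $P_\Gamma$.* By Lemma 12(a), each lies in the spectral subspace of $|H|$ for $[s/2,2s]$. Here $s\approx e^{-\zeta}$ and $\zeta\in[\Gamma+\delta,2\Gamma-\delta]$.
2. *They are orthonormal.* The two vectors from one zero are orthogonal. Distinct zeros at one cut are more than $2\delta$ apart, so their spectral intervals are disjoint. Vectors from different cuts have disjoint supports.
3. *They satisfy $\|Q\mathbf e_\pm\|=1$.* By Lemma 12(a) with $F=\operatorname{sgn}$, the operator $U$ exchanges $\mathbf e$ and $\mathbf e'$. One of these is supported inside $[1,L]$ and the other outside.

It follows that $\frac12\|QP_\Gamma\|_2^2\ge n_\Gamma+n_\Gamma'$ on this event, up to a negligible error. Lemma 10(c) and Cauchy–Schwarz give
$$\tfrac12\mathbb E\|QP_\Gamma\|_2^2\ge\mathbb E(n_\Gamma+n_\Gamma')-C\big(\Gamma^{-0.02}+\Gamma/\sqrt L\big).$$
After increasing $C$, this also holds for bounded $\Gamma$. Summing over dyadic $\Gamma\le\sqrt L$,
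$$\tfrac12\mathbb E\|Q\|_2^2\ge\mathbb E\mathfrak n_L-C.\tag{13}$$

**Conclusion.** By (10), (12) and (13), each of $\sum c_i^2$, $S_L/\ln2$ and $\sum c_i$ differs from $\mathfrak n_L$ by $O(1)$ in $L^1(\mathbb P)$. With (11), this proves the formula for $\mathbb ES_L$. It also proves the claim about $\mathcal V_L=\frac14\sum c_i^2$.

Brownian scaling $W\mapsto\frac12W_{4\,\cdot}$ is ergodic and takes $n_\Gamma$ to $n_{2\Gamma}$. The mean ergodic theorem, applied at each cut, gives $\mathfrak n_L/\ln L\to\frac13$ in $L^1$. Hence $S_L/\ln L\to\frac{\ln2}3$ in $L^1$.

Finally, let $\alpha\ge\frac12$. As a function of $c_i$, the $i$-th summand of $S_L^{(\alpha)}$ is $O(c_i)$ near $0$ and $\ln2+O(1-c_i)$ near $1$. It therefore differs from $c_i\ln2$ by at most $C_\alpha c_i(1-c_i)$. We have shown that $\mathbb E\sum c_i(1-c_i)\le C$, so the claim about Rényi entropies follows. ∎
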